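\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\wind}{\operatorname{wind}}

\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Negative K-theory of algebras of bounded holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $K_{-2}(A)$ has uncountable rank whenever $A$ is a uniformly
closed algebra of bounded holomorphic functions, other than the constants, on
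a connected complex manifold. The disc algebra is contractible, so Aoki's
theorem on the homotopy invariance of $K_{-1}$ of Banach algebras does not
extend to $K_{-2}$. The Hardy algebra $H^\infty$ is a regular coherent ring
with nonzero negative K-theory, and $H^\infty[t]$ is not coherent.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The topological K-groups of a Banach algebra $A$ are homotopy invariant: the
inclusion of the constant paths
$$A\to C([0,1],A)$$
induces an isomorphism on them. Take for instance the disc algebra $A(\D)$ of
functions that are continuous on the closed unit disc and holomorphic inside.
The dilations $f(z)\mapsto f(tz)$ contract it onto $\C$, and so it has the
topological K-theory of a point.

For algebraic K-theory homotopy invariance fails already for $K_1$. It does
hold for $K_0$, and Rosenberg \cite{Ros} conjectured that it holds for the
negative K-groups of $C^*$-algebras. Corti\~nas and Thom \cite{CT} proved this
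for commutative $C^*$-algebras, by passing to finitely generated subalgebras
and resolving their singularities.

Aoki \cite{Aoki1} then found that $K_{-1}$ is homotopy invariant for
\emph{all} Banach algebras. He deduced this from a continuity property under
completed colimits, and he used Reid's singularities \cite{Reid} to show that
the continuity property fails in lower degrees. His examples are shrinking
neighbourhoods of a singular point and do not come from paths. They leave open
whether the lower K-groups of Banach algebras are homotopy invariant, as his
discreteness conjecture \cite[conjecture 7.1]{Aoki2} predicts.

A second reason to expect vanishing for rings of functions on the disc is that
negative K-groups ought to come from singularities. They are zero for regular
noetherian rings. A regular coherent ring $R$ has $K_{-1}(R)=0$, and it has
$K_{-2}(R)=0$ provided that $R[t]$ is coherent \cite[theorem 3.33]{AGH}.
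Schlichting \cite{Sch} conjectured that the negative K-groups vanish for every
abelian category, and Neeman \cite{Nee} constructed a category for which they
do not.

We show that both expectations fail for the classical algebras of function
theory. Write $H^\infty(M)$ for the algebra of bounded holomorphic functions
on a complex manifold $M$, and $A^\infty(\D)$ for the algebra of holomorphic
functions on the open unit disc $\D$ that are smooth up to the boundary.

\begin{theo}
\label{thm:main}
Let $A$ be either
\begin{enumerate}
\item a uniformly closed unital subalgebra of $H^\infty(M)$ containing a
nonconstant function, where $M$ is a connected complex manifold, or
\item a ring with $A^\infty(\D)\subseteq A\subseteq H^\infty(\D)$.
\end{enumerate}
Then $K_{-2}(A)$ contains a free abelian group of rank $2^{\aleph_0}$.
\end{theo}

The classes are modelled on Weibel's description \cite{WeiS} of $K_{-2}$ of a
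normal surface by the loops in the graph of a resolution. We use three
functions $f_0,f_1,f_2$ that satisfy an equation forcing the point
$[f_0:f_1:f_2]$ of $\PP^2$ towards the coordinate triangle when the $f_i$ are
small. The loop in the triangle gives a class in $K_{-2}$. If this class is
zero, then the point can go round the triangle only a bounded number of times
along a path on which certain finitely many functions hardly vary. But by
Schwarz's lemma no bounded holomorphic function varies much on a very small
disc, and we can make the point go round as often as we like on such discs.

Apart from this observation the proof rests on the descent theorems of
Haesemeyer \cite{Hae} and of Kerz, Strunk and Tamme \cite{KST}, and on Wolff's
theorem on ideals in $H^\infty(\D)$. The reduction to a finitely generated
subalgebra and its resolution is borrowed from \cite{CT}.

\begin{ex}
\label{ex:disc}
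Let $A=A(\D)$. The map
$$K_{-2}(A)\to K_{-2}(C([0,1],A))$$
is not surjective. If it were, evaluation at $0$ and evaluation at $1$ would
induce the same map, both being left inverse to it. Composing with the
dilation homomorphism $A\to C([0,1],A)$, we would find that the identity of
$K_{-2}(A)$ factors through $K_{-2}(\C)=0$, contrary to the theorem. The same
argument and Aoki's theorem give $K_{-1}(A)=0$. So homotopy invariance for
Banach algebras fails in the first degree that \cite{Aoki1} leaves open, and
it fails for a uniform algebra.

The polydisc algebras, the ball algebras and the Wiener algebra of absolutely
convergent Taylor series are further contractible examples.
\end{ex}

\begin{remark}
It matters that all elements of $A$ are holomorphic. The classes we construct
for the disc algebra vanish in $C(\overline\D)$, since
$K_{-2}(C(\overline\D))=0$ by \cite{CT}. For the same reason our method does
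not apply to $C^*$-algebras, and we do not decide Rosenberg's original
conjecture in any degree.
\end{remark}

\subsection{Plan}
In section \ref{sec:criterion} we attach classes in $K_{-2}$ to certain
triples of functions, and prove that a linear relation among the classes
bounds the winding of the triples (proposition \ref{prop:criterion}).

In section \ref{sec:functions} we construct triples with unbounded winding and
deduce theorem \ref{thm:main}. We end with the consequences for
$H^\infty(\D)$ and for projective modules.

\subsection{Conventions}
\label{sec:conv}
Schemes are separated and of finite type over $\C$, and $V(\C)$ has the
analytic topology. We write $K$ for nonconnective algebraic K-theory, $\KH$
for Weibel's homotopy K-theory, and $K(X,Z)$ for the fiber of $K(X)\to K(Z)$;
likewise for $\KH$. An abstract blow-up square is a cartesian square
\begin{equation}
\label{eq:square}
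\begin{CD}
E@>>>Y\\@VVV@VVV\\Z@>>>X
\end{CD}
\end{equation}
in which $Z\to X$ is a closed immersion and $Y\to X$ is proper and an
isomorphism over $X\setminus Z$. Let $Z_n\subseteq X$ and $E_n\subseteq Y$ be
defined by the $n$th powers of the ideals of $Z$ and $E$. We use the following
results.

\begin{enumerate}
\item[(a)] $\KH$ commutes with filtered colimits of rings, is invariant under
nilpotent thickenings, and agrees with $K$ on smooth schemes \cite{WeiH}. In
particular $\KH_{-1}$ and $\KH_{-2}$ vanish on smooth schemes.
\item[(b)] On schemes, $\KH$ is the cdh-sheafification of connective K-theory
\cite{Hae}, \cite[theorem 6.3]{KST}. In particular $\KH(X,Z)\to\KH(Y,E)$ is an
equivalence for the square \eqref{eq:square}. We let $\partial$ be the
composite
$$\KH_{i+1}(E)\to\KH_i(Y,E)\cong\KH_i(X,Z)\to\KH_i(X).$$
\item[(c)] The map $\{K_i(X,Z_n)\}_n\to\{K_i(Y,E_n)\}_n$ is an isomorphism of
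pro-groups for every $i$ \cite[theorem A]{KST}.
\item[(d)] A scheme $V$ of dimension one is $K_{-1}$-regular
\cite[theorem B]{KST}, so $K_{-1}(V)\to\KH_{-1}(V)$ is an isomorphism.
\item[(e)] (Wolff.) If $\Phi,\Phi_0,\dots,\Phi_m$ are bounded holomorphic
functions on an open disc and $|\Phi|\le\sum|\Phi_i|$, then
$\Phi^3=\sum v_i\Phi_i$ for some bounded holomorphic functions $v_i$
\cite[theorem VIII.2.3]{Gar}.
\end{enumerate}

The subscripts of a triple $(f_0,f_1,f_2)$ are read modulo $3$, and
$\omega=e^{2\pi i/3}$.

\section{A condition on winding numbers}
\label{sec:criterion}

For $y\in\C^3$ put
$$\theta(y)=|y_0|+\omega|y_1|+\omega^2|y_2|.$$
This is zero only when $|y_0|=|y_1|=|y_2|$. Hence $\theta/|\theta|$ is a
continuous map to the circle from an open subset $U\subseteq\PP^2(\C)$, and
$U$ contains the points of the triangle $T=\{y_0y_1y_2=0\}$. Let
$[\theta]\in H^1(T(\C);\Z)$ be the class of this map.

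The singular cochains of $V(\C)$ form a cdh-sheaf in $V$, and the rank maps
the connective K-theory of $V$ to them. By (b) we get natural homomorphisms
$$\rho\colon\KH_{-n}(V)\to H^n(V(\C);\Z)$$
which commute with the boundary maps of abstract blow-up squares.

\begin{lemma}
\label{lemma:gamma}
There is a class $\gamma\in\KH_{-1}(T)$ with $\rho(\gamma)=[\theta]$.
\end{lemma}

\begin{proof}
Consider the abstract blow-up square with $X=T$, where $Z$ is one side of the
triangle and $Y$ is the union of the other two. Then $E$ consists of two
points, so $\rho\colon\KH_0(E)\to H^0(E(\C);\Z)$ is bijective. Both $Y(\C)$
and $Z(\C)$ are simply connected, so the boundary map
$H^0(E(\C);\Z)\to H^1(T(\C);\Z)$ is onto. Thus $\rho$ maps $\KH_{-1}(T)$ onto
$H^1(T(\C);\Z)$.
\end{proof}

Fix such a $\gamma$. By (a) we may regard it as a class on each thickening
$T_m=\{(y_0y_1y_2)^m=0\}\subseteq\PP^2$.

From now on \eqref{eq:square} is the following square. We take $X=\Spec R$
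with
$$R=\C[x_0,x_1,x_2,h_0,h_1,h_2]\big/
\big((x_0x_1x_2)^3-h_0x_0^{10}-h_1x_1^{10}-h_2x_2^{10}\big),$$
we let $Z$ be defined by $x_0=x_1=x_2=0$, and we let
$Y\subseteq X\times\PP^2$ be the blow-up of $Z$, with projection
$q\colon Y\to\PP^2$. On the chart $y_0=1$ the ideal of $E$ is generated by the
nonzerodivisor $x_0$, and $x_i=x_0y_i$. Cancelling $x_0^9$ from the equation
of $X$ gives
$$(y_1y_2)^3=x_0\big(h_0+h_1y_1^{10}+h_2y_2^{10}\big),$$
and the other two charts are similar. Therefore $q$ maps $E_n$ into $T_{3n}$.
In particular we have a class $q^*\gamma\in\KH_{-1}(E)$.

\begin{lemma}
\label{lemma:xi}
There is a class $\xi\in K_{-2}(R)$ whose image in $\KH_{-2}(R)$ is
$\partial q^*\gamma$.
\end{lemma}

\begin{proof}
By (c) there is an $n$ such that the image of $K_{-2}(Y,E_n)\to K_{-2}(Y,E)$
is contained in the image of $K_{-2}(X,Z)$. By (d) the class $\gamma$ lifts to
$K_{-1}(T_{3n})$. Send this lift along
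$$K_{-1}(T_{3n})\xrightarrow{q^*}K_{-1}(E_n)\to K_{-2}(Y,E_n)\to K_{-2}(Y,E),$$
choose a preimage of the result in $K_{-2}(X,Z)$, and let $\xi$ be its image
in $K_{-2}(X)$. All these maps are compatible with $K\to\KH$, so $\xi$ maps to
$\partial q^*\gamma$.
\end{proof}

Let $A$ be a commutative $\C$-algebra. An \emph{admissible triple} in $A$ is a
triple $f=(f_0,f_1,f_2)$ of elements, not all zero, together with a choice of
$h_i\in A$ such that
$$(f_0f_1f_2)^3=h_0f_0^{10}+h_1f_1^{10}+h_2f_2^{10}.$$
It determines a homomorphism $R\to A$, and we let $\xi(f)\in K_{-2}(A)$ be the
image of $\xi$.

If $f$ is a triple of continuous functions on a space, and $\sigma$ is a path
along which $\theta\circ f$ has no zero, let $\wind(f,\sigma)$ be the total
change of the argument of $\theta\circ f$ along $\sigma$, divided by $2\pi$.

\begin{prop}
\label{prop:criterion}
Let $M$ be a connected complex manifold and let $f^1,\dots,f^L$ be admissible
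triples in $H^\infty(M)$. Let $\sigma_1,\sigma_2,\dots$ be paths in $M$ such
that
\begin{enumerate}
\item no $\theta\circ f^l$ has a zero on any $\sigma_k$,
\item the supremum of each $|f^l_i|$ on $\sigma_k$ tends to zero as
$k\to\infty$, and
\item for every $a\in H^\infty(M)$ the diameter of $a(\sigma_k)$ tends to
zero as $k\to\infty$.
\end{enumerate}
If $c_1,\dots,c_L$ are integers and $\sum c_l\,\xi(f^l)$ maps to zero in
$\KH_{-2}(H^\infty(M))$, then the sequence
$$W_k=\sum_l c_l\wind(f^l,\sigma_k)$$
is bounded.
\end{prop}

\begin{proof}
Suppose not. After passing to a subsequence we have $|W_k|\to\infty$.

By (a) there is a finitely generated subalgebra $R'\subseteq H^\infty(M)$,
containing the triples and their coefficients $h_i$, such that
$\sum c_l\,\xi(f^l)$ maps to zero in $\KH_{-2}(R')$. Since $M$ is connected,
$X'=\Spec R'$ is an integral scheme. Evaluation gives a holomorphic map
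$\psi\colon M\to X'(\C)$ with Zariski dense image. The generators of $R'$ are
bounded functions, so this image is relatively compact. By the third
hypothesis we may pass to a further subsequence for which the paths
$\psi\circ\sigma_k$ converge uniformly to a point $P\in X'(\C)$. By the second
hypothesis all the $f^l_i$ vanish at $P$.

Blow up the product of the nonzero ideals $(f^l_0,f^l_1,f^l_2)$ and resolve
singularities. We obtain a proper birational map $\pi\colon Y'\to X'$ with
$Y'$ smooth, on which each of these ideals becomes invertible. Let
$F=\pi^{-1}(P)$. Choose a dense open subscheme $X'_0\subseteq X'$ over which
$\pi$ is an isomorphism and on which each of the ideals is the unit ideal.

By (a), the groups $\KH_{-1}$ and $\KH_{-2}$ vanish on $P$ and on $Y'$. So the
two outer maps in
$$\KH_{-2}(X')\xleftarrow{\ \cong\ }\KH_{-2}(X',P)\longrightarrow
\KH_{-2}(Y',F)\xleftarrow{\ \cong\ }\KH_{-1}(F)$$
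are isomorphisms, and we get a homomorphism
$\nu\colon\KH_{-2}(X')\to\KH_{-1}(F)$.

The triple $f^l$ defines a map $X'\to X$ which sends $P$ into $Z$. By the
universal property of the blow-up it lifts to a map $Y'\to Y$, which then
sends $F$ into $E$. Let $q_l\colon Y'\to\PP^2$ be the composite of this lift
with $q$. Over $X'_0$ we have $q_l=[f^l_0:f^l_1:f^l_2]$. Comparing the
definitions of $\nu$ and $\partial$, we see that $\nu$ sends the image of
$\xi(f^l)$ to $(q_l|_F)^*\gamma$. Applying $\rho\nu$ to our relation gives
\begin{equation}
\label{eq:relation}
\sum_l c_l\,(q_l|_F)^*[\theta]=0\quad\text{in }H^1(F(\C);\Z).
\end{equation}

The map
$$\Theta=\prod_l\Big(\frac{\theta}{|\theta|}\circ q_l\Big)^{c_l}$$
to the circle is defined on the open neighbourhood $\bigcap_l q_l^{-1}(U)$ of
$F(\C)$. The space $F(\C)$ is a compact polyhedron, so \eqref{eq:relation}
says that $\Theta=e^{i\varphi_0}$ on $F(\C)$ for a continuous real function
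$\varphi_0$. Extend $\varphi_0$ to a bounded continuous function on $Y'(\C)$.
Then $\Theta e^{-i\varphi_0}$ has positive real part on an open neighbourhood
$V$ of $F(\C)$. Hence $\Theta=e^{i\varphi}$ on $V$ for a \emph{bounded}
continuous real function $\varphi$. As $\pi$ is proper, $P$ has an open
neighbourhood $V'$ in $X'(\C)$ with $\pi^{-1}(V')\subseteq V$.

For large $k$ the path $\sigma_k$ lies in $\psi^{-1}(V')$. The complement of
$\psi^{-1}(X'_0)$ is a proper closed analytic subset of $M$, so $\sigma_k$ is
a uniform limit of paths that avoid it. Choose such a path $\sigma'_k$ in
$\psi^{-1}(V')$, so close to $\sigma_k$ that the number
$W'_k=\sum c_l\wind(f^l,\sigma'_k)$ is defined and differs from $W_k$ by at
most $1$. The path $\psi\circ\sigma'_k$ lies in $X'_0$, so it lifts to a path
in $V$. The number $2\pi W'_k$ is the difference of the values of $\varphi$ at
the ends of this lift. Thus $|W_k|\le 1+\sup|\varphi|$ for all large $k$,
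which is a contradiction.
\end{proof}

\section{Triples with unbounded winding}
\label{sec:functions}

To apply proposition \ref{prop:criterion} we need triples that go many times
round the triangle inside very small discs. They are supplied by the following
result, in which $k$ runs through the positive integers.

\begin{prop}
\label{prop:functions}
Let $a_k$ be distinct points of $\D$ with $\sum 11^{3k}|1-a_k|<\infty$, and
let $\delta_k>0$. There are paths $\tau_k$ in $\D$, with $\tau_k$ within
distance $\delta_k$ of $a_k$, and for every set $S$ of positive integers there
is an admissible triple $f^S$ in $A^\infty(\D)$, such that
\begin{enumerate}
\item $\theta\circ f^S$ has no zero on any $\tau_k$,
\item the supremum of each $|f^S_i|$ on $\tau_k$ tends to zero as
$k\to\infty$, and
\item $\wind(f^S,\tau_k)$ is within $1$ of $k$ if $k\in S$, and within $1$ of
$0$ if $k\notin S$.
\end{enumerate}
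\end{prop}

\begin{proof}[Proof of theorem \ref{thm:main}, given proposition
\ref{prop:functions}]
In the first case choose a nonconstant $u\in A$, and multiply it by a constant
so that $\sup|u|=1$ and $1$ lies in the closure of $u(M)$. By the maximum
principle $u$ maps $M$ into $\D$. Every function in $A^\infty(\D)$ is a
uniform limit of polynomials, so composition with $u$ maps $A^\infty(\D)$ into
$A$. In the second case take $M=\D$ and $u(z)=z$. In both cases we have
homomorphisms
$$A^\infty(\D)\xrightarrow{\ u^*\ }A\subseteq H^\infty(M).$$

The points where $du\ne0$ are dense in $M$. We may therefore choose such
points $p_k$ so that the values $a_k=u(p_k)$ are distinct and satisfy
$\sum 11^{3k}|1-a_k|<\infty$. On some disc $|z-a_k|<\eta_k$ there is a
holomorphic section $s_k$ of $u$ with $s_k(a_k)=p_k$. Apply proposition
\ref{prop:functions} with $\delta_k=\eta_k/2k$, and put
$\sigma_k=s_k\circ\tau_k$. If $a\in H^\infty(M)$, then Schwarz's lemma for
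$a\circ s_k$ gives
$$|a-a(p_k)|\le \sup|a|/k\quad\text{on }\sigma_k.$$
So the paths $\sigma_k$ satisfy the hypotheses of proposition
\ref{prop:criterion} for any finite collection of the triples $u^*f^S$.

Choose a family of $2^{\aleph_0}$ infinite sets of positive integers, any two
of which have finite intersection. Let $S_1,\dots,S_L$ be distinct members,
and let $c_1,\dots,c_L$ be integers with $c_1\ne0$. All but finitely many
$k\in S_1$ lie in no other $S_l$, and for these $k$ we have
$$\Big|\sum_l c_l\wind(u^*f^{S_l},\sigma_k)-c_1k\Big|\le\sum_l|c_l|.$$
By proposition \ref{prop:criterion} the class $\sum c_l\,\xi(u^*f^{S_l})$ has
nonzero image in $\KH_{-2}(H^\infty(M))$. Hence the classes
$\xi(u^*f^S)\in K_{-2}(A)$, for $S$ in the family, are linearly independent.
\end{proof}

For the proof of proposition \ref{prop:functions} we work on the larger disc
$\Omega=\{|z+1|<2\}$. It contains every point of $\overline\D$ except $1$,
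which lies on its boundary. On $\Omega$ the function $1-z$ has positive real
part, and using the principal root we put
$$g(z)=\tfrac1{10}\exp\big(-(1-z)^{-1/2}\big).$$
This function has no zeros, and
$|g(z)|\le\frac1{10}\exp\big(-|1-z|^{-1/2}/\sqrt2\big)$.

\begin{lemma}
\label{lemma:smooth}
If $\Phi\in H^\infty(\Omega)$, then $g\Phi$ restricts to an element of
$A^\infty(\D)$.
\end{lemma}

\begin{proof}
For $z\in\overline\D$ we have $|1+z|^2+|1-z|^2\le4$, so the distance from $z$
to the boundary of $\Omega$ is at least $|1-z|^2/4$. Cauchy's estimates on the
disc of radius $|1-z|^2/8$ about $z$ show that every derivative of $g\Phi$
tends to zero as $z\to1$ in $\overline\D$. At the other points of
$\overline\D$ the function is holomorphic.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:functions}]
The hypothesis on the $a_k$ implies the Blaschke condition for $\Omega$. So
there is a Blaschke product $B$ on $\Omega$ with a zero of order $11^{3k}$ at
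each $a_k$ and no other zeros. Put $G=gB$. The idea is to add to the triple
$(G,0,0)$, near each $a_k$, a chain of monomials which take turns in being the
largest as we approach $a_k$.

\emph{The monomials.} Fix $k$. Put $N=3k$, $\zeta=z-a_k$ and $d_j=11^{N-j}$
for $0\le j\le N$. Write $G=c\,\zeta^{d_0}e$, where $c\neq0$ is a constant and
$e$ is holomorphic on $\Omega$ with $e(a_k)=1$. Choose a positive
$r_0<\min(\delta_k,1)$ so small that the disc $\Delta_k=\{|\zeta|\le r_0\}$
lies in $\D$, and that on $\Delta_k$ we have
$$\tfrac12\le|e|^9\le2\qquad\text{and}\qquad|c||\zeta|^{d_0}\le|g|/2N.$$
We also arrange that the discs $\Delta_k$ for different $k$ are disjoint.

For positive constants $\varepsilon_1,\dots,\varepsilon_N$, still to be
chosen, put
$$m_0=G,\quad \mu_0=|c||\zeta|^{d_0},\qquad
m_j=\varepsilon_j\zeta^{d_j}e^9,\quad \mu_j=\varepsilon_j|\zeta|^{d_j}
\quad(1\le j\le N).$$
The $m_j$ are holomorphic on $\Omega$, the $\mu_j$ are increasing functions of
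$|\zeta|$, and $\mu_j/2\le|m_j|\le2\mu_j$ on $\Delta_k$. Outside $\Delta_k$ we
have
$$|m_j|\le\varepsilon_j|c|^{-9}r_0^{\,d_j-9d_0}\,|G|^9\qquad(j\ge1).$$

We choose the $\varepsilon_j$, together with radii $r_0>r_1>\dots>r_N>0$, by
induction. Suppose that $\mu_j$ and $r_j$ are given. Take
$\varepsilon_{j+1}\le\mu_j(r_j)^{10}$, and so small that
$$\varepsilon_{j+1}\le|g|/2N\ \text{ on }\Delta_k,\qquad
|m_{j+1}|\le2^{-k}|G|^9/N\ \text{ outside }\Delta_k.$$
Since $d_j>10\,d_{j+1}$, we can then take $r_{j+1}<r_j$ such that
$\mu_j\le\mu_{j+1}^{10}$ whenever $|\zeta|\le r_{j+1}$.

On $\Delta_k$ put $\mu=\max_j\mu_j$, so that $\mu\le|g|/2N$. We claim that on
$\Delta_k$
\begin{equation}
\label{eq:small}
\mu_l\le\mu_j^{10}\quad\text{if $l<j$ and $|\zeta|\le r_j$, and also if $l>j$
and $|\zeta|\ge r_j$.}
\end{equation}
In the first case $\mu_l\le\mu_{l+1}\le\dots\le\mu_{j-1}\le\mu_j^{10}$,
because all these numbers are less than $1$. In the second case
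$\mu_l\le\varepsilon_l\le\varepsilon_{j+1}\le\mu_j(r_j)^{10}\le\mu_j^{10}$.

\emph{The triple.} Write $m_{j,k}$ for the function $m_j$ belonging to $k$.
Given $S$, define $f=f^S$ by
$$(f_0,f_1,f_2)=(G,0,0)+(b_0,b_1,b_2),\qquad
b_i=\sum_{k\in S}\ \sum_{\substack{1\le j\le 3k\\ j\equiv i\bmod3}}m_{j,k}.$$
Outside $\Delta_k$ the terms belonging to $k$ have total size at most
$2^{-k}|G|^9$. A compact subset of $\Omega$ meets only finitely many of the
$\Delta_k$, so the $f_i$ are holomorphic on $\Omega$.

At a point outside $\bigcup_{k\in S}\Delta_k$ we put $\mu=|G|$. There
$|b_i|\le\mu^9$ for all $i$.

Now let $k\in S$ and consider a point of $\Delta_k$. The terms belonging to
other values of $k$ contribute at most $|G|^9\le2\mu^9$ to each $f_i$. The
terms $m_l$ with $\mu_l\le\mu^{10}$ contribute at most $2N\mu^{10}\le\mu^9$.
So by \eqref{eq:small}, up to errors of absolute value at most $3\mu^9$,
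\begin{equation}
\label{eq:shape}
(f_j,f_{j+1},f_{j+2})\approx
\begin{cases}
(m_j,m_{j+1},0)&\text{if }r_{j+1}\le|\zeta|\le r_j,\\
(m_j,0,0)&\text{if $|\zeta|=r_j$, or if $j=N$ and $|\zeta|\le r_N$.}
\end{cases}
\end{equation}
In each case the maximum $\mu$ is attained by one of the monomials displayed.

Everywhere on $\Omega$ we have $\mu\le|g|\le1/10$, and so
$3\mu^9\le\mu/100$. It follows that at every point of $\Omega$
\begin{equation}
\label{eq:size}
\mu/3\le\max_i|f_i|\le3\mu\qquad\text{and}\qquad\min_i|f_i|\le3\mu^9.
\end{equation}

\emph{Admissibility.} By \eqref{eq:size} the $f_i$ are not all zero and
$|f_i|\le3|g|$. So $f_i\in A^\infty(\D)$ by lemma \ref{lemma:smooth}.
Moreover
$$|f_0f_1f_2|\le27\mu^{11}\le3^{13}|g|\sum_i|f_i|^{10}.$$
Apply Wolff's theorem (e) on $\Omega$ to the holomorphic function
$f_0f_1f_2/(3^{13}g)$ and the functions $f_i^{10}$. It gives
$v_i\in H^\infty(\Omega)$ with
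$$(f_0f_1f_2)^3=\sum_i3^{39}g^3v_i\,f_i^{10}.$$
The coefficients $h_i=3^{39}g^3v_i$ lie in $A^\infty(\D)$ by lemma
\ref{lemma:smooth}, so $f$ is admissible.

\emph{Winding.} Let $\tau_k$ be the segment on which $\zeta$ is real and
decreases from $r_0$ to $r_N$. It does not depend on $S$, and $\mu>0$ on it.
The first assertion of the proposition follows from \eqref{eq:size}, since the
three numbers $|f_i|$ are not all equal where $\mu>0$. The second holds
because $|f_i|\le3|g|$ and the discs $\Delta_k$ shrink to the point $1$.

If $k\notin S$, then $|f_1|,|f_2|\le\mu/100$ and $|f_0|\ge\mu/3$ along
$\tau_k$. The argument of $\theta\circ f$ therefore stays within $\pi/6$ of
$0$, and $|\wind(f,\tau_k)|<1$.

Let $k\in S$. By \eqref{eq:shape}, the same estimate shows that the argument
of $\theta\circ f$ at $\zeta=r_j$ is within $\pi/6$ of $2\pi j/3$, modulo
$2\pi$. Since $1+\omega+\omega^2=0$, we have
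$$\theta\circ f=\big(|f_j|-|f_{j+2}|\big)\omega^j
+\big(|f_{j+1}|-|f_{j+2}|\big)\omega^{j+1}.$$
This lies on the closed ray spanned by $\omega^{j+2}$ only if
$|f_j|=|f_{j+1}|\le|f_{j+2}|$, and by \eqref{eq:shape} that does not happen
for $r_{j+1}\le\zeta\le r_j$. So if $\alpha$ is the continuous argument of
$\theta\circ f$ along $\tau_k$ with $|\alpha(r_0)|<\pi/6$, induction on $j$
gives $|\alpha(r_j)-2\pi j/3|<\pi/6$ for all $j$. Taking $j=N=3k$, we find
that $\wind(f,\tau_k)$ is within $1$ of $k$.
\end{proof}

We turn to the Hardy algebra $H^\infty=H^\infty(\D)$. Its coherence is due to
McVoy and Rubel \cite{MR}; we recall the short argument because it also gives
regularity.

\begin{cor}
\label{cor:hardy}
The ring $H^\infty$ is coherent and every finitely presented
$H^\infty$-module has projective dimension at most two, yet
$K_{-2}(H^\infty)\ne0$. The polynomial ring $H^\infty[t]$ is not coherent.
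\end{cor}

\begin{proof}
The kernel of an $m\times n$ matrix over $H^\infty$, acting on $(H^2)^n$, is
closed and invariant under multiplication by $z$. By the Beurling--Lax theorem
\cite{Lax} it equals $\Lambda\,(H^2)^r$, where $r\le n$ and $\Lambda$ is an
$n\times r$ matrix over $H^\infty$ whose boundary values are isometries almost
everywhere. Since $|\Lambda v|=|v|$ on the circle, the bounded elements of the
kernel form the free module $\Lambda\,(H^\infty)^r$. This proves the first two
statements, and the third is a case of theorem \ref{thm:main}. If
$H^\infty[t]$ were coherent, then $K_{-2}(H^\infty)$ would vanish by
\cite[theorem 3.33]{AGH}.
\end{proof}

Corti\~nas and Thom \cite{CT} show that if $X$ is compact and contractible,
then all finitely generated projective modules over Laurent polynomial rings
with coefficients in $C(X)$ are free. The holomorphic analogue is false.

\begin{cor}
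\label{cor:laurent}
Let $A$ be as in theorem \ref{thm:main}, for instance the disc algebra or
$H^\infty$. There are finitely generated projective
$A[s^{\pm1},t^{\pm1}]$-modules that are not stably isomorphic to any module
extended from $A$.
\end{cor}

\begin{proof}
By Bass's fundamental theorem \cite[chapter XII]{Bass}, $K_{-2}(A)$ is a
direct summand of the cokernel of $K_0(A)\to K_0(A[s^{\pm1},t^{\pm1}])$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} gives only a lower bound. We have not determined the
group $K_{-2}(H^\infty)$, and we do not know whether the disc algebra or
$H^\infty$ has nonzero K-groups below degree $-2$.
\end{remark}

\end{document}
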